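\documentclass[12pt]{amsart}

\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\avec}{\mathbf{a}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Simplicial cell balls with few facets]{Simplicial cell balls with few facets and the simplexity of the cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The standard triangulation of the $n$-cube has $n!$ facets, and earlier constructions improve on it by an exponential factor. We prove that the minimum number of facets is $\sqrt{n!}\,e^{\Theta(n)}$, both for triangulations without new vertices and for arbitrary simplicial cell balls subdividing the cube. A similar square root law holds for all products of simplices. As applications, we find the order of growth of the smallest simplicial cell decompositions of powers of a hyperbolic manifold, and we triangulate the $n$-torus with $\sqrt{n!}\,e^{O(n)}$ facets.
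\end{abstract}

\maketitle

\section{Introduction}

A finite poset $P$ with a least element is \textit{simplicial} if all its lower intervals are Boolean lattices. It is then the face poset of a regular CW-complex $|P|$ glued from simplices \cite{Bj}. We call $P$ a \textit{simplicial cell decomposition} of any space homeomorphic to $|P|$, and a \textit{simplicial cell ball} if this space is a ball. The maximal cells are the \textit{facets}, and $f(P)$ denotes their number.

The face numbers of simplicial cell spheres were determined by Stanley \cite{St} and Masuda \cite{Ma}. Those of simplicial cell balls were determined by Murai \cite{Mu2}, who completed work of Kolins \cite{Ko} and asked for further manifolds that admit such a description. For any space, the first thing to find is the least possible number of facets. Murai \cite{Mu1} settled the case of a product of two spheres. Much less is known for products with many factors, where the basic case is the old problem of triangulating the cube economically \cite{Mar}, \cite[Chapter 6]{DRS}. In this paper we solve that problem up to an exponential factor.

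Let $X$ be a convex polytope. A simplicial cell ball $P$ \textit{subdivides} $X$ if there is a homeomorphism $|P|\to X$ under which every face of $X$ corresponds to a subcomplex. Let $s(X)$ be the least number of facets of such a ball. Let $t(X)$ be the least number of facets of a geometric triangulation of $X$ that uses only the vertices of $X$. Clearly $s(X)\le t(X)$. For the cube $I^n=[0,1]^n$, the number $t(I^n)$ is called its \textit{simplexity}.

The standard triangulation gives $t(I^n)\le n!$, and Haiman \cite{Ha} gained an exponential factor. Lower bounds come from Hadamard's inequality and its weighted versions \cite{Sm,Gl}. The best bounds known to us are the following \cite{Gl,OS}.

\begin{theorem}[Glazyrin, Orden--Santos]
\label{known}
One has
$$(n+1)^{(n-1)/2}\le t(I^n)\le O(0.816^n\, n!).$$
\end{theorem}

These bounds place $\log t(I^n)$ only between $(\frac12+o(1))\,n\log n$ and $(1+o(1))\,n\log n$. Our main result shows that the first value is the correct one.

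\begin{theorem}
\label{cube}
One has
$$\Big(\frac{\pi}{\sqrt e}-o(1)\Big)^{n}\sqrt{n!}\ \le\ s(I^n)\ \le\ t(I^n)\ \le\ \pi^n\sqrt{\frac{n!}{n+1}}.$$
\end{theorem}

The lower bound also improves Theorem \ref{known}, whose left side is $(\sqrt e+o(1))^n\sqrt{n!}$. Indeed $\sqrt e=1.648\ldots$ and $\pi/\sqrt e=1.905\ldots$.

For a vector $\avec=(a_1,\dots,a_r)$ of positive integers with sum $n$, put
$$X_\avec=\Delta^{a_1}\times\cdots\times\Delta^{a_r},\qquad m(\avec)=\frac{n!}{a_1!\cdots a_r!},$$
where $\Delta^a$ is the $a$-simplex. The staircase triangulation of $X_\avec$ has $m(\avec)$ facets.

\begin{theorem}
\label{simplices}
For every $\avec$ one has
$$(2/\pi)^{n/2}\sqrt{m(\avec)}\ \le\ s(X_\avec)\ \le\ t(X_\avec)\ \le\ \pi^n\sqrt{m(\avec)}.$$
\end{theorem}

For a triangulable compact manifold $M$, let $c(M)$ be the least number of facets of a simplicial cell decomposition of $M$. If $M$ is closed, connected and oriented, its \textit{simplicial volume} $\|M\|$ is the infimum of the $\ell^1$-norms of real singular cycles representing the fundamental class \cite{Gr}. Ordering the vertices of a decomposition shows that $\|M\|\le c(M)$.

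\begin{theorem}
\label{manifolds}
Let $\avec$ and $n$ be as above.
\begin{itemize}
\item[(1)] If $P_i$ is a pure simplicial poset of dimension $a_i$ for each $i$, then $|P_1|\times\cdots\times|P_r|$ has a simplicial cell decomposition with at most
$$\pi^n\sqrt{m(\avec)}\,f(P_1)\cdots f(P_r)$$
facets. It is a simplicial complex if all $P_i$ are.
\item[(2)] If $M_i$ is a closed connected oriented $a_i$-manifold for each $i$, then
$$\|M_1\times\cdots\times M_r\|\le \pi^n\sqrt{m(\avec)}\,\|M_1\|\cdots\|M_r\|.$$
\item[(3)] Fix a closed connected oriented hyperbolic manifold $M$ of dimension $a\ge2$, and let $n=ar$. As $r\to\infty$, both $\log c(M^r)$ and $\log\|M^r\|$ are equal to $\frac12 n\log n+O(n)$ if $a\ge3$, and to $\frac12 n\log n+O(n\log\log n)$ if $a=2$.
\end{itemize}
\end{theorem}

The classical forms of (1) and (2) have the factor $m(\avec)$. By (3), the square root cannot be replaced by a smaller power. The lower bounds on $c(M^r)$ that come from Betti numbers \cite{NS} are only exponential in $n$, so they are far from the truth for these manifolds.

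\begin{corollary}
\label{torus}
The $n$-torus has a simplicial cell decomposition with at most $(2\pi)^n\sqrt{n!}$ facets and a triangulation with at most $(3\pi)^n\sqrt{n!}$ facets. Over any commutative ring, the $n\times n$ determinant is a sum of at most $(2\pi)^n\sqrt{n!}$ terms, each a product of one linear form in each row.
\end{corollary}

The standard simplicial cell decomposition of the torus has $(n+1)!$ facets \cite{DPS}. In characteristic zero, the best bound on the tensor rank of the determinant known to us is the Bell number $B_n$ \cite{HGJ}, and $\log B_n\sim n\log n$.

Two questions remain open. We do not determine the base of the exponential factor in Theorem \ref{cube}, and we have no matching lower bound for the torus.

The upper bounds come from a regular triangulation with suitably distributed random heights. Its expected size is computed by a change of variables of the kind used for Poisson--Delaunay mosaics \cite{Dw}, \cite[Chapter 10]{SW}. The outcome resembles the square root laws for real zeros of random polynomials \cite{EK}. The lower bounds for polytopes follow the weighted volume approach of \cite{Sm,Gl}, with the volume form of the Fisher information metric as the weight. Section 2 contains all the lower bounds, and Section 3 contains the constructions.

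\section{Proof of the lower bounds}

We write points of $\Delta^a$ in barycentric coordinates $p=(p_0,\dots,p_a)$. We identify $\Delta^a$ with a simplex in $\RR^a$ by dropping $p_0$, and put $dp=dp_1\cdots dp_a$. Dirichlet's integral gives
$$\kappa_a:=\int_{\Delta^a}\frac{dp}{\sqrt{p_0\cdots p_a}}=\frac{\pi^{(a+1)/2}}{\Gamma(\frac{a+1}2)}.$$
In particular $\kappa_1=\pi$.

\begin{lemma}
\label{kappa}
For $a\ge1$ one has $(2\pi)^{a/2}\le\kappa_a\sqrt{a!}\le\pi^a$.
\end{lemma}

\begin{proof}
Let $b_a=\kappa_a\sqrt{a!}$. The inequalities hold for $b_1=\pi$ and $b_2=2\sqrt2\,\pi$. The ratio $b_{a+2}/b_a=2\pi\sqrt{(a+2)/(a+1)}$ lies between $2\pi$ and $\pi^2$.
\end{proof}

For a set $S$ of $n+1$ points in $\RR^n$, let $\delta(S)$ be the absolute value of the determinant with columns $(1,v)$, $v\in S$. This is $n!$ times the volume of the convex hull of $S$. The next well-known identity is used for both the lower and the upper bounds.

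\begin{lemma}
\label{binet}
If $\mu$ is a probability distribution on a finite set $A\subset\RR^n$, then its covariance matrix satisfies
$$\det\Cov(\mu)=\sum_{S\subset A,\ \#S=n+1}\delta(S)^2\prod_{v\in S}\mu(v).$$
\end{lemma}

\begin{proof}
Consider the matrix $\sum_v\mu(v)(1,v)(1,v)^{\mathsf T}$. Its determinant equals the left side by taking a Schur complement, and equals the right side by the Cauchy--Binet formula.
\end{proof}

\subsection{Proof of the lower bound in Theorem \ref{simplices}}\

\begin{lemma}
\label{cover}
If $P$ subdivides an $n$-polytope $X$, then $X$ is the union of $f(P)$ possibly degenerate affine $n$-simplices.
\end{lemma}

\begin{proof}
Identify $|P|$ with $X$. Let $g:X\to X$ be the map which fixes the vertices of $P$ and is affine in the barycentric coordinates of each cell. Each face of $X$ is convex and is a subcomplex, so $g$ maps it into itself. Hence the linear homotopy from $g$ to the identity preserves $\partial X$. Thus $g$ has degree one and is surjective.
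\end{proof}

For an interior point $x=(p^{(1)},\dots,p^{(r)})$ of $X_\avec\subset\RR^n$, define
$$w(x)=\prod_{i=1}^r\big(p^{(i)}_0\cdots p^{(i)}_{a_i}\big)^{-1/2}.$$
Then $\int_{X_\avec}w=\kappa_{a_1}\cdots\kappa_{a_r}$. Fix a nondegenerate simplex $\sigma\subset X_\avec$ with vertices $v_0,\dots,v_n$, and put $\delta=\delta(\{v_0,\dots,v_n\})$. We parametrize $\sigma$ by $x(\lambda)=\sum_j\lambda_jv_j$ with $\lambda\in\Delta^n$, so that $dx=\delta\,d\lambda$.

\begin{lemma}
\label{pointwise}
For $\lambda$ in the interior of $\Delta^n$ one has
$$\delta\, w(x(\lambda))\le(\lambda_0\cdots\lambda_n)^{-1/2}.$$
\end{lemma}

\begin{proof}
Let $Y=(Y_1,\dots,Y_r)$ be the random point which equals $v_j$ with probability $\lambda_j$. Its mean is $x(\lambda)=(p^{(1)},\dots,p^{(r)})$. Lemma \ref{binet} and Fischer's inequality for positive definite block matrices give
$$\delta^2\lambda_0\cdots\lambda_n=\det\Cov(Y)\le\prod_{i=1}^r\det\Cov(Y_i).$$
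Let $Z_i$ be a random vertex of $\Delta^{a_i}$, chosen according to the barycentric coordinates of $Y_i$. Since $\EE(Z_i\mid Y_i)=Y_i$, the matrix $\Cov(Z_i)-\Cov(Y_i)$ is positive semidefinite. The distribution of $Z_i$ is $p^{(i)}$, so $\det\Cov(Z_i)=p^{(i)}_0\cdots p^{(i)}_{a_i}$ by Lemma \ref{binet}. Therefore $\delta^2\lambda_0\cdots\lambda_n\le w(x(\lambda))^{-2}$.
\end{proof}

Integrating over $\Delta^n$ gives $\int_\sigma w\le\kappa_n$. Degenerate simplices have measure zero, so Lemmas \ref{cover} and \ref{kappa} yield
$$s(X_\avec)\ge\frac{\kappa_{a_1}\cdots\kappa_{a_r}}{\kappa_n}\ge(2/\pi)^{n/2}\sqrt{m(\avec)}.$$
This is the lower bound in Theorem \ref{simplices}.

\subsection{Proof of the lower bound in Theorem \ref{cube}}\

Now let $X_\avec=I^n$, so that $w(x)=\prod_i(x_i(1-x_i))^{-1/2}$. To obtain a better constant, we cut $\sigma$ into subexponentially many pieces and apply Lemma \ref{pointwise} only at their centroids. Put $N=n+1$.

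\begin{lemma}
\label{centroid}
If $B\subset\Delta^n$ has positive measure $|B|$ and centroid $\mu$, then
$$|B|\le N^N\mu_0\cdots\mu_n/n!.$$
\end{lemma}

\begin{proof}
All $\mu_j$ are positive. Let $\ell(y)=\sum_jy_j/\mu_j$. Substituting $y=u\lambda$ with $u>0$ and $\lambda\in\Delta^n$, we get
$$\mu_0\cdots\mu_n=\int_{\RR_{>0}^N}e^{-\ell(y)}dy=n!\int_{\Delta^n}\ell(\lambda)^{-N}d\lambda.$$
The mean of $\ell$ on $B$ is $N$. By Jensen's inequality, the last integral is at least $|B|N^{-N}$.
\end{proof}

The next lemma is an instance of Maurey's empirical method \cite{Pi}.

\begin{lemma}
\label{maurey}
For every integer $k\ge1$, the simplex $\sigma\subset I^n$ is a union of at most $N^k$ convex sets of $\ell^1$-diameter at most $n/\sqrt k$.
\end{lemma}

\begin{proof}
Let $V$ be the set of averages of $k$ vertices of $\sigma$, with repetitions allowed. Then $\#V\le N^k$. For $\lambda\in\Delta^n$, let $y$ be the average of $k$ independent vertices with distribution $\lambda$. Each coordinate of $y$ has variance at most $1/(4k)$, so $\EE|y-x(\lambda)|^2\le n/(4k)$. Thus every point of $\sigma$ is within Euclidean distance $\frac12\sqrt{n/k}$ of $V$. The intersections of $\sigma$ with the Voronoi cells of $V$ are convex and have Euclidean diameter at most $\sqrt{n/k}$. The Cauchy--Schwarz inequality gives the bound on their $\ell^1$-diameter.
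\end{proof}

Fix $\varepsilon>0$ and put
$$w_\varepsilon(x)=\prod_{i=1}^n\big((x_i+\varepsilon)(1+\varepsilon-x_i)\big)^{-1/2},\qquad
\pi_\varepsilon=\int_0^1\frac{du}{\sqrt{(u+\varepsilon)(1+\varepsilon-u)}}.$$
Then $w_\varepsilon\le w$ and $\int_{I^n}w_\varepsilon=\pi_\varepsilon^n$. Also, $\log w_\varepsilon$ is $\frac1{2\varepsilon}$-Lipschitz on $I^n$ for the $\ell^1$-norm.

Consider a piece of positive volume in Lemma \ref{maurey}. Write it as $x(B)$ with $B\subset\Delta^n$, and let $\mu$ be the centroid of $B$. Since $B$ is convex, $\mu\in B$. Hence $w_\varepsilon\le Rw(x(\mu))$ on the piece, where $R=\exp(n/(2\varepsilon\sqrt k))$. Lemmas \ref{pointwise} and \ref{centroid} give
$$\int_{x(B)}w_\varepsilon\le R\,\delta\,w(x(\mu))\,|B|
\le R\,\frac{N^N\sqrt{\mu_0\cdots\mu_n}}{n!}\le R\,\frac{N^{N/2}}{n!},$$
where the last step uses $\mu_0\cdots\mu_n\le N^{-N}$.

Take $k=\lceil\sqrt n\,\rceil$. Then $RN^k=e^{o(n)}$. Summing over the pieces and using Stirling's formula, we obtain
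$$\int_\sigma w_\varepsilon\le\frac{e^{n/2+o(n)}}{\sqrt{n!}}$$
uniformly in $\sigma$. By Lemma \ref{cover},
$$\liminf_{n\to\infty}\big(s(I^n)/\sqrt{n!}\,\big)^{1/n}\ge\pi_\varepsilon/\sqrt e.$$
Since $\pi_\varepsilon\to\pi$ as $\varepsilon\to0$, the lower bound in Theorem \ref{cube} follows.

\subsection{Proof of the lower bounds in Theorem \ref{manifolds}(3)}\

In dimension at least three we use the barycenter method of Besson, Courtois and Gallot \cite{BCG}, in the form given by Lafont and Schmidt \cite{LS}. The argument is theirs. We include it to exhibit the dependence on $n$.

\begin{lemma}
\label{hyp3}
If $M$ is a closed connected oriented hyperbolic manifold of dimension $a\ge3$ and $n=ar$, then
$$\|M^r\|\ge(2\pi)^{-n}\vol(M)^r\sqrt{n!}.$$
\end{lemma}

\begin{proof}
For $\xi\in\partial\HH^a$, let $\beta_\xi$ be the Busemann function vanishing at a fixed base point. Its gradient $u_\xi$ is a unit vector field and its Hessian is $I-u_\xi u_\xi^{\mathsf T}$. Let $\nu_y$ be the visual probability measure on $\partial\HH^a$ seen from $y\in\HH^a$.

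Given $y_0,\dots,y_n\in\HH^a$ and $\lambda\in\Delta^n$, put $\nu=\sum_j\lambda_j\nu_{y_j}$. The function $\int\beta_\xi\,d\nu(\xi)$ is proper and has positive definite Hessian. Let $b(\lambda)$ be its minimum point. The map $b:\Delta^n\to\HH^a$ is smooth and sends the $j$th vertex to $y_j$. The construction commutes with isometries and with restriction to faces.

Fix an interior point $\lambda$. At the point $b(\lambda)$, put
$$K=\int u_\xi u_\xi^{\mathsf T}\,d\nu,\qquad q_j=\int u_\xi\,d\nu_{y_j}.$$
The matrix $K$ is positive definite with trace $1$. Differentiating $\int u_\xi\,d\nu=0$ gives
$$(I-K)\,db=-\sum_jq_j\,d\lambda_j.$$
Give $\Delta^n$ the metric $|\zeta|^2=\sum_j\zeta_j^2/\lambda_j$. Its volume form is $(\lambda_0\cdots\lambda_n)^{-1/2}d\lambda$, so the total volume is $\kappa_n$. For every vector $z$ at $b(\lambda)$, the Cauchy--Schwarz inequality shows
$$\Big\langle z,\sum_j\zeta_jq_j\Big\rangle^2\le|\zeta|^2\sum_j\lambda_j\langle z,q_j\rangle^2\le|\zeta|^2\langle Kz,z\rangle.$$
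So, in an orthonormal frame, the coordinates $\eta_1,\dots,\eta_a$ of $K^{-1/2}\sum_jq_j\,d\lambda_j$ are $1$-forms of norm at most $1$. The pullback of the hyperbolic volume form by $b$ is
$$\pm\frac{\sqrt{\det K}}{\det(I-K)}\ \eta_1\wedge\cdots\wedge\eta_a.$$
Let $k_1\ge\cdots\ge k_a$ be the eigenvalues of $K$. Then $1-k_1\ge k_2+k_3\ge\sqrt{\det K}$, and $1-k_i\ge\frac12$ for $i\ge2$. Hence the coefficient above has absolute value at most $2^a$.

Straighten each singular simplex of $M^r$ by lifting its vertices to $(\HH^a)^r$ and applying the construction in every factor. As $(\HH^a)^r$ is contractible, this chain map is chain homotopic to the identity. On a straight $n$-simplex, the volume form of $M^r$ pulls back to a wedge of $n$ forms of norm at most $1$, multiplied by a number of absolute value at most $2^n$. By Hadamard's inequality, its integral is at most $2^n\kappa_n$ in absolute value. Therefore $\vol(M)^r\le2^n\kappa_n\|M^r\|$, and Lemma \ref{kappa} applies.
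\end{proof}

For surfaces we use the polygon form representing the Euler class, which appears in the work of Kontsevich \cite{Kon}.

\begin{lemma}
\label{hyp2}
Let $M$ be a closed connected oriented hyperbolic surface. Put $n=2r$, $N=n+1$ and $L=\lceil\log_2N\rceil$. Then
$$\|M^r\|\ge\frac{|\chi(M)|^r\,n!}{\sqrt N\,(NL/2)^r}.$$
\end{lemma}

\begin{proof}
Choose a $\pi_1(M)$-equivariant function $\HH^2\to\partial\HH^2$, not necessarily continuous. Applying it to the vertices of a lift of a singular simplex $\sigma$ of $M$ gives points $\xi_0,\xi_1,\dots$ on the circle. Cut the circle at some other point to order them, and put
$$\omega_\sigma=\sum_{\xi_j<\xi_l}d\lambda_j\wedge d\lambda_l.$$
The integral of $\omega_\sigma$ over a $2$-face is $\frac12$, $-\frac12$ or $0$, according as the three corresponding points are positively oriented, negatively oriented or not distinct. This is $\frac1{2\pi}$ times the signed area of the ideal triangle that they span.

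A constant $2$-form on a simplex is determined by its integrals over the $2$-faces. So $\omega_\sigma$ depends neither on the lift nor on the cut, and it is compatible with faces and degeneracies. The signed area of ideal triangles is a cocycle representing the area class. Hence the forms $\omega_\sigma$ represent a class with value $|\chi(M)|$ on $[M]$.

By the simplicial de Rham theorem \cite[Chapter 2]{Du}, wedge products of such compatible forms represent cup products. Thus the cocycle
\begin{equation}
\label{cocycle}
(\sigma_1,\dots,\sigma_r)\longmapsto\int_{\Delta^n}\omega_{\sigma_1}\wedge\cdots\wedge\omega_{\sigma_r}
\end{equation}
has value $|\chi(M)|^r$ on $[M^r]$. Here $\sigma_1,\dots,\sigma_r$ are the components of a singular $n$-simplex of $M^r$.

It remains to bound \eqref{cocycle}. Split the ordered list of the distinct points $\xi_j$ into two halves, and repeat on each half. This process has at most $L$ levels. It expresses each $\omega_{\sigma_i}$ as a sum of forms
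$$\Big(\sum_{j\in J}d\lambda_j\Big)\wedge\Big(\sum_{j\in J'}d\lambda_j\Big),$$
where the sets $J,J'$ occurring on one level are pairwise disjoint. The sum of $\sqrt{\#J\,\#J'}$ over all terms is therefore at most $NL/2$.

A wedge of $n$ such $1$-forms, with coefficient vectors $z_1,\dots,z_n\in\RR^N$, equals $\pm\det(\mathbf 1,z_1,\dots,z_n)\,d\lambda$, where $\mathbf 1=(1,\dots,1)$. By Hadamard's inequality, \eqref{cocycle} is at most $\sqrt N(NL/2)^r/n!$ in absolute value. Evaluating it on fundamental cycles proves the lemma.
\end{proof}

Since $c(M^r)\ge\|M^r\|$, these two lemmas and Stirling's formula give the lower bounds in Theorem \ref{manifolds}(3).

\section{Proof of the upper bounds}

The construction has two steps.
\begin{itemize}
\item[(I)] In Lemma \ref{exact}, we lift the points of a finite configuration to random heights and find the exact probability that a given simplex occurs in the resulting triangulation.
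\item[(II)] In Theorem \ref{general}, we bound the sum of these probabilities by an integral which is multiplicative under products.
\end{itemize}
The heights are independent and identically distributed, so the triangulation induced on a face is of the same kind. This lets us pass from polytopes to manifolds.

Let $A\subset\RR^n$ be a finite set whose affine span is $\RR^n$. For $v\in A$, let $h(v)$ be the logarithm of an exponential random variable of mean $1$, independently for different $v$. Thus
\begin{equation}
\label{law}
\Pr(h(v)>u)=\exp(-e^u),\qquad\text{and $h(v)$ has density }e^u\exp(-e^u).
\end{equation}
Project the lower faces of the convex hull of the points $(v,h(v))$ to $\RR^n$. With probability one, the heights satisfy none of the finitely many minimal affine dependencies of $A$. The projection is then a triangulation $T_A$ of the convex hull of $A$, with vertices in $A$ \cite[Chapter 2]{DRS}. Its restriction to a face $F$ of the convex hull is the triangulation defined by the heights on $A\cap F$.

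For $\theta\in\RR^n$, define a probability distribution on $A$ by
$$\mu_\theta(v)=\frac{e^{\langle\theta,v\rangle}}{Z(\theta)},\qquad Z(\theta)=\sum_{v\in A}e^{\langle\theta,v\rangle}.$$

\begin{lemma}
\label{exact}
Let $S\subset A$ have $n+1$ elements. The probability that $S$ spans a facet of $T_A$ is
$$n!\,\delta(S)\int_{\RR^n}\prod_{v\in S}\mu_\theta(v)\,d\theta,$$
where the expression is read as $0$ if $\delta(S)=0$.
\end{lemma}

\begin{proof}
Suppose $\delta(S)>0$. Let $\varphi(x)=u+\langle\theta,x\rangle$ be the affine function which agrees with $h$ on $S$. Up to an event of probability zero, $S$ spans a facet if and only if $h(v)>\varphi(v)$ for all $v\in A\setminus S$. The linear map $(u,\theta)\mapsto(\varphi(v))_{v\in S}$ has Jacobian $\delta(S)$. By \eqref{law}, the required probability is
\begin{align*}
&\delta(S)\int_{\RR^n}\int_\RR\ \prod_{v\in S}e^{\varphi(v)}\exp(-e^{\varphi(v)})\prod_{v\in A\setminus S}\exp(-e^{\varphi(v)})\,du\,d\theta\\
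&\qquad=\delta(S)\int_{\RR^n}\prod_{v\in S}e^{\langle\theta,v\rangle}\int_\RR e^{(n+1)u}\exp\big(-e^uZ(\theta)\big)\,du\,d\theta.
\end{align*}
The substitution $y=e^uZ(\theta)$ shows that the inner integral is $n!/Z(\theta)^{n+1}$.
\end{proof}

\begin{theorem}
\label{general}
The expected number of facets of $T_A$ satisfies
$$\EE f(T_A)\le\sqrt{\frac{n!}{n+1}}\ \int_{\RR^n}\sqrt{\det\Cov(\mu_\theta)}\ d\theta.$$
\end{theorem}

\begin{proof}
In the sums below, $S$ runs over the $(n+1)$-element subsets of $A$. Expanding $(\sum_v\mu_\theta(v))^{n+1}=1$ gives
$$\sum_S\prod_{v\in S}\mu_\theta(v)\le\frac1{(n+1)!}.$$
By the Cauchy--Schwarz inequality and Lemma \ref{binet},
$$\sum_S\delta(S)\prod_{v\in S}\mu_\theta(v)\le\sqrt{\frac{\det\Cov(\mu_\theta)}{(n+1)!}}.$$
Multiply by $n!$, integrate over $\theta$, and apply Lemma \ref{exact}.
\end{proof}

\begin{remark}
The source of the square root is easy to see for the cube. The facets of $T_A$ behave like simplices with independent random vertices. The determinant of such a simplex is of order $\sqrt{n!}$ up to exponential factors, while every facet of the standard triangulation has determinant $1$.
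\end{remark}

\subsection{Proof of the upper bounds in Theorems \ref{cube} and \ref{simplices}}\

First let $A$ be the vertex set of $\Delta^a$, and put $p=\mu_\theta$. The map $\theta\mapsto p$ is a diffeomorphism from $\RR^a$ onto the interior of $\Delta^a$. It is the gradient of $\log Z$, so its Jacobian matrix is $\Cov(\mu_\theta)$. This matrix has determinant $p_0\cdots p_a$ by Lemma \ref{binet}. Hence
$$\int_{\RR^a}\sqrt{\det\Cov(\mu_\theta)}\,d\theta=\int_{\Delta^a}\frac{dp}{\sqrt{p_0\cdots p_a}}=\kappa_a.$$

Now let $A$ be the vertex set of $X_\avec$, and write $T_\avec=T_A$. Then $\mu_\theta$ is the product of the corresponding distributions on the factors. Its covariance matrix is block diagonal, so the integral in Theorem \ref{general} factors. With Lemma \ref{kappa}, we obtain
\begin{equation}
\label{main}
\EE f(T_\avec)\le\sqrt{\frac{n!}{n+1}}\ \kappa_{a_1}\cdots\kappa_{a_r}\le\pi^n\sqrt{m(\avec)}.
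\end{equation}
Some choice of heights gives at most the expected number of facets. This completes the proof of Theorem \ref{simplices}. For $\avec=(1,\dots,1)$, the first inequality in \eqref{main} and $\kappa_1=\pi$ complete the proof of Theorem \ref{cube}.

\subsection{Proof of Theorem \ref{manifolds} and Corollary \ref{torus}}\

\begin{proof}[Proof of Theorem \ref{manifolds}]
(1) The product $|P_1|\times\cdots\times|P_r|$ is a regular CW-complex whose cells are products of simplices. It has $f(P_1)\cdots f(P_r)$ maximal cells, each a copy of $X_\avec$. Give its vertices independent heights with the law \eqref{law}, and triangulate every cell by these heights.

These triangulations agree on common faces, so they form a simplicial cell decomposition. The vertices of a single cell are distinct, so each maximal cell receives a triangulation distributed as $T_\avec$. The bound follows from \eqref{main} and linearity of expectation. If all $P_i$ are simplicial complexes, then the product is a polytopal complex, and the result is a simplicial complex.
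\medskip

(2) In this part we allow $\avec$ to have zero entries. Order the vertices of $X_\avec$ lexicographically. Regard each facet of $T_\avec$ as an affine singular simplex with its vertices in increasing order, and give it the sign of its orientation. Let $z_\avec$ be the expectation of the sum of these signed simplices. It is a real singular chain of $\ell^1$-norm at most $\EE f(T_\avec)$.

The inclusions of the faces of $X_\avec$ preserve the order of the vertices and the law of the heights. Therefore $\partial z_\avec$ is the sum of the corresponding chains on the facets of $X_\avec$, with the usual signs of the product orientation. It follows that
$$\sigma_1\otimes\cdots\otimes\sigma_r\longmapsto(\sigma_1\times\cdots\times\sigma_r)_*z_\avec,\qquad a_i=\dim\sigma_i,$$
is a natural chain map from the tensor product of the real singular chain complexes of $r$ spaces to that of their product. In degree $0$ it is the usual identification. By the method of acyclic models, it induces the cross product in homology. Apply it to fundamental cycles of $M_1,\dots,M_r$ and use \eqref{main}.
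\medskip

(3) By (1), we have $\|M^r\|\le c(M^r)\le\pi^nc(M)^r\sqrt{n!}$. The lower bounds were proved in Lemmas \ref{hyp3} and \ref{hyp2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{torus}]
The circle has a simplicial cell decomposition with two edges and a triangulation with three. So the statements about the torus follow from Theorem \ref{manifolds}(1).

Let $P$ be a simplicial cell decomposition of the $n$-torus, and order its vertices. Identify $H^1(|P|;\ZZ)$ with $\ZZ^n$, and choose representing cocycles linearly in $y\in\ZZ^n$. The value of the cocycle of $y$ on an edge $e$ is then an integral linear form $\ell_e(y)$. For a facet $\sigma$, let $e_i(\sigma)$ be its edge joining the $(i-1)$th and $i$th vertices, counted from $0$. With a suitable orientation, the formula for the cup product gives
$$\det(y_1,\dots,y_n)=\big\langle y_1\smile\cdots\smile y_n,[P]\big\rangle=\sum_\sigma\pm\,\ell_{e_1(\sigma)}(y_1)\cdots\ell_{e_n(\sigma)}(y_n).$$
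This is an identity of polynomials over $\ZZ$ with $f(P)$ terms, so it holds over every commutative ring.
\end{proof}

\begin{thebibliography}{HGJ}

\bibitem[BCG]{BCG} G. Besson, G. Courtois and S. Gallot, Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem[Bj]{Bj} A. Bj\"orner, Posets, regular CW complexes and Bruhat order, European J. Combin. \textbf{5} (1984), 7--16.

\bibitem[DRS]{DRS} J. A. De Loera, J. Rambau and F. Santos, \textit{Triangulations: Structures for Algorithms and Applications}, Springer, 2010.

\bibitem[DPS]{DPS} K. Dilks, T. K. Petersen and J. R. Stembridge, Affine descents and the Steinberg torus, Adv. in Appl. Math. \textbf{42} (2009), 423--444.

\bibitem[Du]{Du} J. L. Dupont, \textit{Curvature and Characteristic Classes}, Lecture Notes in Math. 640, Springer, 1978.

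\bibitem[Dw]{Dw} R. A. Dwyer, Higher-dimensional Voronoi diagrams in linear expected time, Discrete Comput. Geom. \textbf{6} (1991), 343--367.

\bibitem[EK]{EK} A. Edelman and E. Kostlan, How many zeros of a random polynomial are real?, Bull. Amer. Math. Soc. \textbf{32} (1995), 1--37.

\bibitem[Gl]{Gl} A. Glazyrin, Lower bounds for the simplexity of the $n$-cube, Discrete Math. \textbf{312} (2012), 3656--3662.

\bibitem[Gr]{Gr} M. Gromov, Volume and bounded cohomology, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{56} (1982), 5--99.

\bibitem[Ha]{Ha} M. Haiman, A simple and relatively efficient triangulation of the $n$-cube, Discrete Comput. Geom. \textbf{6} (1991), 287--289.

\bibitem[HGJ]{HGJ} R. Houston, A. P. Goucher and N. Johnston, A new formula for the determinant and bounds on its tensor and Waring ranks, Combin. Probab. Comput. \textbf{33} (2024).

\bibitem[Ko]{Ko} S. Kolins, $f$-vectors of simplicial posets that are balls, J. Algebraic Combin. \textbf{34} (2011); arXiv:1009.1917.

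\bibitem[Kon]{Kon} M. Kontsevich, Intersection theory on the moduli space of curves and the matrix Airy function, Comm. Math. Phys. \textbf{147} (1992), 1--23.

\bibitem[LS]{LS} J.-F. Lafont and B. Schmidt, Simplicial volume of closed locally symmetric spaces of non-compact type, Acta Math. \textbf{197} (2006), 129--143.

\bibitem[Mar]{Mar} P. S. Mara, Triangulations for the cube, J. Combin. Theory Ser. A \textbf{20} (1976), 170--177.

\bibitem[Ma]{Ma} M. Masuda, $h$-vectors of Gorenstein* simplicial posets, Adv. Math. \textbf{194} (2005), 332--344.

\bibitem[Mu1]{Mu1} S. Murai, Face vectors of simplicial cell decompositions of manifolds, Israel J. Math. \textbf{195} (2013), 187--213.

\bibitem[Mu2]{Mu2} S. Murai, $h$-vectors of simplicial cell balls, Trans. Amer. Math. Soc. \textbf{365} (2013); arXiv:1105.1859.

\bibitem[NS]{NS} I. Novik and E. Swartz, Socles of Buchsbaum modules, complexes and posets, Adv. Math. \textbf{222} (2009), 2059--2084.

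\bibitem[OS]{OS} D. Orden and F. Santos, Asymptotically efficient triangulations of the $d$-cube, Discrete Comput. Geom. \textbf{30} (2003), 509--528.

\bibitem[Pi]{Pi} G. Pisier, Remarques sur un r\'esultat non publi\'e de B. Maurey, S\'eminaire d'Analyse Fonctionnelle 1980--1981, Exp. 5, \'Ecole Polytechnique, 1981.

\bibitem[SW]{SW} R. Schneider and W. Weil, \textit{Stochastic and Integral Geometry}, Springer, 2008.

\bibitem[Sm]{Sm} W. D. Smith, A lower bound for the simplexity of the $n$-cube via hyperbolic volumes, European J. Combin. \textbf{21} (2000), 131--137.

\bibitem[St]{St} R. P. Stanley, $f$-vectors and $h$-vectors of simplicial posets, J. Pure Appl. Algebra \textbf{71} (1991), 319--331.

\end{thebibliography}

\end{document}
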